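\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title[Open 4-Manifolds with Uniformly Positive Scalar Curvature]{Decomposition of Open 4-Manifolds and Failure of Contractible Rigidity under Uniformly Positive Scalar Curvature}
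\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An oriented open $4$-manifold carries a complete metric of uniformly positive scalar curvature if and only if it is obtained from closed $4$-orbifolds of positive scalar curvature by locally finite surgeries on points and circles. We prove this and use it to construct continuum many pairwise nonhomeomorphic contractible $4$-manifolds with uniformly positive scalar curvature and bounded geometry. We also show that the punctured $K3$ surface has no complete metric of uniformly positive scalar curvature. These results settle a question of Chang--Weinberger--Yu and a question of Chodosh--Maximo--Mukherjee, both in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

In dimension three, the topology of complete manifolds with uniformly positive scalar curvature reduces to the closed case. An orientable $3$-manifold has such a metric exactly when it is a possibly infinite connected sum of closed manifolds of positive scalar curvature. This is due to Gromov and Wang \cite{Gromov,Wang}, after work of Chang--Weinberger--Yu \cite{CWY} and Bessi\`eres--Besson--Maillot \cite{BBM}. In particular, the only contractible example is $\R^3$. That rigidity survives under nonnegative scalar curvature, as shown by Chodosh--Lai--Xu \cite{CLX} for bounded geometry and by You--Zhang \cite{YouZhang} in general. This paper concerns dimension four, where two questions have marked the limit of what is known.

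\medskip
\noindent\textbf{Chang--Weinberger--Yu's question \cite{CWY}, \cite[Question 1.5]{CMM}.}
Does any contractible smooth $4$-manifold other than the standard $\R^4$ carry a complete metric of uniformly positive scalar curvature?

\medskip
Chodosh--Maximo--Mukherjee \cite{CMM} proved that such a manifold is homeomorphic to $\R^4$ if it is the interior of a compact manifold. Deng \cite{Deng} obtained rigidity for locally conformally flat metrics of bounded geometry. He also constructed non-Euclidean contractible $n$-manifolds with complete metrics of positive scalar curvature for $n\geq4$, but with a uniform lower bound only for $n\geq6$. Under nonnegative Ricci curvature and Euclidean volume growth, An--Yoon \cite{AnYoon} showed that a contractible $4$-manifold is homeomorphic to $\R^4$.

\medskip
\noindent\textbf{Chodosh--Maximo--Mukherjee's question \cite[\S1]{CMM}.}
Does the punctured $K3$ surface, with its standard smooth structure, carry a complete metric of uniformly positive scalar curvature?

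\medskip
As explained in \cite{CMM}, every punctured closed simply connected spin manifold of dimension at least six has such a metric, whatever its $\widehat A$-genus. A negative answer must therefore use something special to low dimensions.

We answer both questions through a four-dimensional decomposition theorem. All orbifolds below are oriented and four-dimensional, with isolated singularities modeled on $\R^4/\Gamma$. A \emph{$0$-surgery} removes conical neighborhoods of two points, regular or singular, and glues the resulting copies of $S^3/\Gamma$ by an orientation-reversing isometry. A \emph{$1$-surgery} replaces a copy of $S^1\times D^3$ in the regular part by $D^2\times S^2$.

\begin{theorem}\label{thm:decomposition}
An oriented open $4$-manifold $M$ admits a complete metric with $R\geq1$ if and only if it is obtained from a countable disjoint union of closed orbifolds of positive scalar curvature by a locally finite family of disjoint $0$-surgeries, followed by a locally finite family of disjoint $1$-surgeries.

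If the intersection form of $M$ vanishes, the orbifolds can be chosen with $b_2=0$.
\end{theorem}

Surgery on circles preserves positive scalar curvature in dimension four but not in dimension three. Performed infinitely often, it creates topology at infinity.

\begin{theorem}\label{thm:contractible}
There are continuum many pairwise nonhomeomorphic contractible open subsets of $S^4$, none homeomorphic to $\R^4$, each of which admits a complete metric with $R\geq1$, bounded curvature, and positive injectivity radius.
\end{theorem}

\begin{theorem}\label{thm:signature}
Let $W$ be a compact spin $4$-manifold whose interior admits a complete metric with $R\geq1$. Then the signature of $W$ is determined by the spin $3$-manifold $\partial W$, and it is zero if $\partial W=S^3$. In particular, the punctured $K3$ surface admits no such metric.
\end{theorem}

The same methods apply to aspherical manifolds.

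\begin{theorem}\label{thm:aspherical}
If an oriented aspherical open $4$-manifold admits a complete metric with $R\geq1$, then its fundamental group has homological dimension at most one, and is free if it is finitely presented. Conversely, every countable locally free group, for instance $\Q$, is the fundamental group of such a manifold.
\end{theorem}

These results have three limitations. Unlike \cite{YouZhang}, they assume uniform positivity; the example $T^2\times\R^2$ shows that Theorems~\ref{thm:decomposition} and~\ref{thm:aspherical} fail under $R>0$ alone. Theorem~\ref{thm:decomposition} reduces the open classification to the closed one, which is not solved here. Finally, we do not decide whether some exotic $\R^4$ has a complete metric with $R\geq1$, although Corollary~\ref{cor:exotic} excludes a class of large ones.

An \emph{open} manifold is smooth, connected, noncompact, and without boundary. An \emph{exhaustion} of $M$ is a sequence of compact smooth domains $K_j\subset\Int K_{j+1}$, $j\geq1$, with union $M$. The domains need not be connected. We write
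$$
Y_j:=\partial K_j,\qquad V_j:=K_j\setminus\Int K_{j-1},\qquad K_0:=\varnothing.
$$
Mean curvature is taken with respect to the outward normal, so that Euclidean balls have $H>0$.

The proof of Theorem~\ref{thm:decomposition} passes through an intermediate property of exhaustions.

\begin{definition}\label{def:cap}
A \emph{cap} is a compact oriented orbifold obtained from finitely many cones $D^4/\Gamma$, where $\Gamma$ may be trivial, by attaching finitely many $1$-handles.
\end{definition}

\begin{definition}[Positive capping property]\label{def:PC}
An oriented open $4$-manifold satisfies property $\mathrm{(PC)}$ if it has an exhaustion and caps $C_j$ with $\partial C_j=Y_j$ such that each closed orbifold
\begin{equation}\label{eq:Xj}
X_j:=C_{j-1}\cup_{Y_{j-1}}V_j\cup_{Y_j}(-C_j),\qquad C_0:=\varnothing,
\end{equation}
admits positive scalar curvature.
\end{definition}

The equivalence in Theorem~\ref{thm:decomposition} is the following cycle of implications.

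\begin{proposition}[Topological reduction]\label{prop:reduction}
In the situation of \eqref{eq:Xj}, the manifold $M$ is obtained from $\bigsqcup_jX_j$ by locally finite $0$-surgeries followed by locally finite $1$-surgeries.
\end{proposition}

\begin{proposition}\label{prop:assembly}
An open manifold obtained in this way from closed orbifolds of positive scalar curvature admits a complete metric with $R\geq1$.
\end{proposition}

\begin{theorem}\label{thm:capping}
An oriented open $4$-manifold with a complete metric satisfying $R\geq1$ has property $\mathrm{(PC)}$. The first domain $K_1$ may be required to contain any given compact set.
\end{theorem}

Here is the idea of Theorem~\ref{thm:capping}. Gromov's $\mu$-bubbles give an exhaustion whose boundaries admit positive scalar curvature \cite{Gromov}, and this is the geometric input of \cite{CMM}. We also need to control the regions $V_j$ between the bubbles, whose boundary mean curvature has no sign. The fact that the bubbles are minimizing, and not just stable, yields a trace inequality. It absorbs the negative part of the mean curvature and shows that the conformally covariant form
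\begin{equation}\label{eq:Q}
Q_V(u):=\int_V\bigl(6|\nabla u|^2+Ru^2\bigr)+2\int_{\partial V}Hu^2
\end{equation}
is positive on both sides of every bubble. The theorems of Perelman and Marques then supply caps that match the boundary conformal classes, and positivity of \eqref{eq:Q} persists under gluing.

The use of orbifolds and of $0$- and $1$-surgeries comes from Bamler--Li--Mantoulidis \cite{BLM}, who cut closed $4$-manifolds along minimal hypersurfaces. The conformal gluing principle is due to Akutagawa--Botvinnik \cite{AB}. The analytic step should also be compared with Wang--Zhu \cite{WangZhu}, who obtain uniformly positive scalar curvature from sufficiently slow quadratic decay. The manifolds in Theorem~\ref{thm:contractible} are complements of continua of Case--Chamberlin type \cite{CC}. Towers of this kind, whose bonding maps kill homology but not the fundamental group, already underlie Deng's examples \cite{Deng}. What is new for them here is the uniform bound and bounded geometry.

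Section~\ref{sec:reduction} proves Proposition~\ref{prop:reduction}. Section~\ref{sec:capping} proves Theorem~\ref{thm:capping}, and Section~\ref{sec:assembly} proves Proposition~\ref{prop:assembly}. The contractible manifolds are constructed in Section~\ref{sec:towers}. Section~\ref{sec:main} completes the proofs of the four main theorems.

\section{Topological reduction to closed orbifolds}\label{sec:reduction}

\subsection{Caps}

We first record what is unchanged by capping a boundary.

\begin{lemma}\label{lem:cap-topology}
Let $V$ be a compact oriented $4$-manifold, and let $X=V\cup C$ be a closed orbifold, where $C$ is a cap.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The rational intersection form of $X$ is that of $V$ modulo its radical. Thus $\sign X=\sign V$, and $b_2(X)=0$ if the form of $V$ vanishes.
\item Every spin structure on $\partial C$ extends uniquely to an orbifold spin structure on $C$.
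\end{enumerate}
\end{lemma}

\begin{proof}
Oriented orbifolds satisfy rational Poincar\'e duality, and $C$ is homotopy equivalent to a graph. Hence
$$
H_2(X,V;\Q)\cong H_2(C,\partial C;\Q)\cong H^2(C;\Q)=0.
$$
So $H_2(V;\Q)\to H_2(X;\Q)$ is surjective. It preserves intersection numbers, and the form of $X$ is nondegenerate. This proves (i).

Remove a small cone about each vertex of $C$. What remains is a collar of $\partial C$ with $3$-handles attached, and spin structures extend uniquely over $3$-handles. A spin structure on $S^3/\Gamma$ is a lift of $\Gamma$ to $\operatorname{Spin}(4)$, which is the same as an orbifold spin structure on $D^4/\Gamma$.
\end{proof}

\subsection{Proof of the topological reduction}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
The orbifolds $X_j$ and $X_{j+1}$ contain oppositely oriented copies of $C_j$. We recover $M$ by deleting the interiors of both copies and inserting $Y_j\times[-1,1]$, for every $j$. We express this operation by surgeries.

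Let $S$ be the union of the boundaries of the cones of $C_j$. Delete the interiors of the cones from both copies and insert $S\times[-1,1]$. This is one $0$-surgery for each cone.

Now let $I\times D^3$ be a $1$-handle of $C_j$, attached along $\partial I\times D^3\subset S$. Its two copies, together with $\partial I\times D^3\times[-1,1]$, form
$$
\partial\bigl(I\times[-1,1]\bigr)\times D^3\cong S^1\times D^3.
$$
Replace this set by $(I\times[-1,1])\times S^2\cong D^2\times S^2$. This is a $1$-surgery. The manifold $Y_j$ is obtained from $S$ by replacing each $\partial I\times D^3$ with $I\times S^2$. Therefore, once all handles have been treated, the region between $V_j$ and $V_{j+1}$ is $Y_j\times[-1,1]$.

For each $j$ there are finitely many surgeries, and they involve only the two copies of $C_j$. Both families are thus disjoint and locally finite.
\end{proof}

\section{Minimizing exhaustions and the positive capping theorem}\label{sec:capping}

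In this section $(M,g)$ is a complete oriented open $4$-manifold with $R\geq1$.

\subsection{An exhaustion by \texorpdfstring{$\mu$}{mu}-bubbles}\label{sec:bubbles}

Smoothing a distance function gives a smooth proper function $\rho:M\to[0,\infty)$ with $|\nabla\rho|\leq2$. Choose regular values
$$
\min\rho<a_1<b_1<a_2<b_2<\cdots,\qquad b_j-a_j\geq8\pi,
$$
with $a_1$ as large as desired. On the band $A_j:=\{a_j<\rho<b_j\}$ set
$$
h:=-\frac12\tan\frac{\pi(\rho-m_j)}{b_j-a_j},\qquad m_j:=\frac{a_j+b_j}{2}.
$$
Then $|\nabla h|\leq\frac18(1+4h^2)$, and in particular
\begin{equation}\label{eq:h}
2|\nabla h|\leq h^2+\tfrac12.
\end{equation}

Fix a regular value $c_j\in(a_j,b_j)$ and put $\Omega_j^0:=\{\rho<c_j\}$. Consider
$$
\mathcal A_j(\Omega):=\Per(\Omega)-\int_{A_j}\bigl(\chi_\Omega-\chi_{\Omega_j^0}\bigr)h
$$
on sets of finite perimeter with $\Omega\mathbin{\triangle}\Omega_j^0\Subset A_j$. Since $h\to+\infty$ at $\{\rho=a_j\}$ and $h\to-\infty$ at $\{\rho=b_j\}$, this functional has a minimizer $\Omega_j$ with smooth compact boundary $Y_j\subset A_j$; see \cite{Gromov} and \cite[Proposition 12]{ChodoshLi}. The barrier argument proving this is local near $\partial A_j$, so $A_j$ need not be connected. The domains $K_j:=\overline{\Omega_j}$ form an exhaustion.

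\begin{lemma}\label{lem:boundary-positive}
The hypersurface $Y_j=\partial K_j$ has mean curvature $H=h$, and its induced metric is conformal to a metric of positive scalar curvature.
\end{lemma}

\begin{proof}
The first variation gives $H=h$. The second variation, the Gauss equation, and \eqref{eq:h} give
$$
\int_{Y_j}\bigl(2|\nabla\psi|^2+R_{Y_j}\psi^2\bigr)
\geq\int_{Y_j}\bigl(R+h^2-2|\nabla h|\bigr)\psi^2
\geq\frac12\int_{Y_j}\psi^2
$$
for all smooth $\psi$. Hence the conformal Laplacian $-8\Delta+R_{Y_j}$ is positive. Its first eigenfunction on each component provides the conformal change.
\end{proof}

\subsection{Conformal positivity between the bubbles}

The next inequality is where minimality is used.

\begin{lemma}[Trace inequality]\label{lem:trace}
If $\phi\geq0$ is Lipschitz with compact support in $A_j$, then
\begin{align}
\int_{Y_j}\phi&\leq\int_{K_j}\bigl(|\nabla\phi|+h\phi\bigr),\label{eq:trace-in}\\
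\int_{Y_j}\phi&\leq\int_{M\setminus K_j}\bigl(|\nabla\phi|-h\phi\bigr).\label{eq:trace-out}
\end{align}
\end{lemma}

\begin{proof}
By approximation we may take $\phi$ smooth. Almost every $s>0$ is a regular value of both $\phi$ and $\phi|_{Y_j}$. For such $s$, comparison of $\Omega_j$ with $\Omega_j\setminus\{\phi>s\}$ gives
$$
\mathcal H^3\bigl(Y_j\cap\{\phi>s\}\bigr)
\leq\mathcal H^3\bigl(\Omega_j\cap\{\phi=s\}\bigr)+\int_{\Omega_j\cap\{\phi>s\}}h.
$$
Integrating in $s$ and using the coarea formula proves \eqref{eq:trace-in}. Comparison with $\Omega_j\cup\{\phi>s\}$ proves \eqref{eq:trace-out} in the same way.
\end{proof}

\begin{proposition}\label{prop:Q-positive}
For every $j$ and every $u\in C^\infty(V_j)$,
$$
Q_{V_j}(u)\geq\int_{V_j}\Bigl(2|\nabla u|^2+\frac12u^2\Bigr).
$$
\end{proposition}

\begin{proof}
Write $h=h_+-h_-$ with $h_\pm\geq0$. As a boundary of $V_j$, the hypersurface $Y_j$ has mean curvature $h\geq-h_-$, while $Y_{j-1}$ has mean curvature $-h\geq-h_+$.

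On $K_j\cap A_j\subset V_j$, the function $\phi=h_-u^2$ is supported in $K_j\cap\{\rho\geq m_j\}$, which is compact in $A_j$. Extend it across $Y_j$ to a nonnegative Lipschitz function with compact support in $A_j$. By \eqref{eq:trace-in}, the inequality $4|h||u||\nabla u|\leq4|\nabla u|^2+h^2u^2$, and \eqref{eq:h},
\begin{align*}
2\int_{Y_j}h_-u^2
&\leq\int_{V_j\cap A_j\cap\{h<0\}}\bigl(2|\nabla h|u^2+4|h||u||\nabla u|-2h^2u^2\bigr)\\
&\leq\int_{V_j\cap A_j}\Bigl(4|\nabla u|^2+\frac12u^2\Bigr).
\end{align*}
For $j\geq2$, apply \eqref{eq:trace-out} on $A_{j-1}$ to $\phi=h_+u^2$. The same calculation gives
$$
2\int_{Y_{j-1}}h_+u^2\leq\int_{V_j\cap A_{j-1}}\Bigl(4|\nabla u|^2+\frac12u^2\Bigr).
$$
The two bands are disjoint. Substituting these estimates and $R\geq1$ into \eqref{eq:Q} finishes the proof.
\end{proof}

\subsection{Caps with prescribed boundary metric}

We use the following standard fact several times. Let $\gamma_t$, $0\leq t\leq1$, be a smooth path of metrics with scalar curvature greater than $\kappa$ on a closed manifold, constant near its endpoints. Then for large $L$,
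\begin{equation}\label{eq:concordance}
dt^2+\gamma_{t/L}\quad\text{has scalar curvature greater than }\kappa.
\end{equation}

\begin{lemma}\label{lem:cap-metric}
Let $(Y,\gamma)$ be a closed oriented $3$-manifold of positive scalar curvature. There is a cap $C$ with $\partial C=Y$ and a metric of positive scalar curvature on $C$ equal to $dt^2+\gamma$ near $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected. By Perelman's classification \cite{Perelman}, it is a connected sum of spherical space forms and copies of $S^1\times S^2$. Hence it bounds a cap $C$.

Each cone $D^4/\Gamma$ has a rotationally symmetric metric of positive scalar curvature that is a product near the boundary. By Gajer's theorem \cite{Gajer}, such a metric extends over the trace of a surgery of codimension at least three, again as a product near the boundary. This applies to the $1$-handles of $C$. Let $\gamma'$ be the resulting boundary metric.

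Marques \cite{Marques} proved that the space of metrics of positive scalar curvature on $Y$, modulo diffeomorphisms, is path-connected. After changing the identification of $\partial C$ with $Y$, and orienting $C$ accordingly, we can therefore join $\gamma'$ to $\gamma$ through such metrics. Adding the collar \eqref{eq:concordance} completes the construction.
\end{proof}

\subsection{Conformal gluing}

Call $Q_V$ \emph{coercive} if $Q_V(u)\geq c\|u\|_{H^1(V)}^2$ for some $c>0$. Under the change $g\mapsto w^2g$, the form $Q_V(u)$ becomes $Q_V(wu)$, so coercivity is conformally invariant. The following version of the gluing theorem of \cite{AB} is proved by smoothing the corner, as in \cite{Miao}.

\begin{lemma}\label{lem:gluing}
Let $V$ and $C$ be compact Riemannian orbifolds whose smooth boundaries are identified by a conformal diffeomorphism. If $Q_V$ and $Q_C$ are coercive, then $V\cup C$ admits positive scalar curvature.
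\end{lemma}

\begin{proof}
After a conformal change on $C$, the identification is an isometry. Let $Y$ be the common boundary, and let $t$ be the signed distance to $Y$, positive in $C$. Near $Y$ the glued metric is
$$
dt^2+\gamma_t,\qquad \gamma_t=\beta_t+|t|B,\qquad
B:=\tfrac12\bigl(\partial_t\gamma|_{0+}-\partial_t\gamma|_{0-}\bigr).
$$
Here $\beta$ is $C^{1,1}$ and smooth away from $t=0$, and $\tr_{\gamma_0}B=-(H_V+H_C)$.

Choose a smooth function $m$ with $m(t)=|t|$ for $|t|\geq1$, and put $m_\eps(t):=\eps m(t/\eps)$. Replace $|t|$ by $m_\eps(t)$. Also smooth $\beta$ within $\{|t|<\eps\}$, with uniformly bounded $C^2$ norm. This gives smooth metrics $g_\eps$ converging uniformly to the glued metric. The only second $t$-derivative in the scalar curvature of $dt^2+\gamma_t$ is $-\tr_{\gamma_t}\partial_t^2\gamma_t$. Hence
$$
R_{g_\eps}=(H_V+H_C)\,m_\eps''(t)+O(1)\qquad\text{on }\{|t|\leq\eps\}.
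$$
Now $\int m_\eps''=2$, the integral of $|m_\eps''|$ is independent of $\eps$, and
$$
\|u(t,\cdot)\|_{L^2(Y)}\leq c'\|u\|_{H^1},\qquad
\|u(t,\cdot)-u(0,\cdot)\|_{L^2(Y)}\leq c'|t|^{1/2}\|u\|_{H^1}.
$$
It follows that, uniformly in $u$,
$$
\int_{V\cup C}\bigl(6|\nabla u|_{g_\eps}^2+R_{g_\eps}u^2\bigr)\,dV_{g_\eps}
=Q_V(u)+Q_C(u)+o(1)\|u\|_{H^1}^2.
$$
For small $\eps$ the operator $-6\Delta+R_{g_\eps}$ is therefore positive. If $w>0$ is a first eigenfunction on each component, then $w^2g_\eps$ has positive scalar curvature.
\end{proof}

\subsection{Proof of the positive capping theorem}

\begin{proof}[Proof of Theorem~\ref{thm:capping}]
Take the exhaustion of Subsection~\ref{sec:bubbles}. Since $K_1\supset\{\rho\leq a_1\}$, it can be made to contain any given compact set. By Lemma~\ref{lem:boundary-positive}, the conformal class of $g|_{Y_j}$ contains a metric $\gamma_j$ of positive scalar curvature. Let $C_j$ be the cap for $(Y_j,\gamma_j)$ given by Lemma~\ref{lem:cap-metric}.

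The form $Q_{C_j}$ is coercive because $R>0$ and $H=0$. The form $Q_{V_j}$ is coercive by Proposition~\ref{prop:Q-positive}. Lemma~\ref{lem:gluing}, applied to $V_j$ and $C_{j-1}\sqcup(-C_j)$, shows that $X_j$ admits positive scalar curvature.
\end{proof}

\section{Locally finite surgery}\label{sec:assembly}

We now perform infinitely many Gromov--Lawson surgeries \cite{GL}. Since both the uniform bound and completeness must be retained, we recall the construction in the form we need.

\subsection{The neck}

\begin{lemma}\label{lem:neck}
Let $S$ be a point of a Riemannian orbifold, or a framed circle in its regular part, and suppose that $R>\kappa>0$ along $S$. For every sufficiently small closed tube $T$ about $S$, the manifold $T\setminus S$ has a metric with $R>\kappa$, unchanged near $\partial T$, which consists of the following consecutive parts.
\begin{enumerate}[label=\textup{(\roman*)}]
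\item A compact collar of $\partial T$ ending in a product cylinder of length one. This collar has a $1$-Lipschitz map to $T$ equal to the identity near $\partial T$.
\item A compact transition region.
\item A product half-cylinder over the round $S^3(\delta)/\Gamma$ if $S$ is a point, or over $S^1\times S^2(\delta)$ if $S$ is a circle.
\end{enumerate}
Any sufficiently small $\delta>0$ may be prescribed.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $S$, and let $q\in\{2,3\}$ be the dimension of the normal sphere. The level sets of $r$ have mean curvature $H_r$ and second fundamental form $A_r$ satisfying
$$
H_r=\frac qr+O(1),\qquad H_r^2-|A_r|^2=\frac{q(q-1)}{r^2}+O(r^{-1}).
$$
Consider the hypersurface in $T\times\R$ determined by a curve $(r(s),t(s))$ with $r'=-\cos\theta$ and $t'=\sin\theta$, where $\theta$ increases from $0$ to $\pi/2$. If $T$ is small, the Gauss equation gives for its scalar curvature
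\begin{align}
\widehat R
&=R+\bigl(H_r^2-|A_r|^2-2\Ric(\partial_r,\partial_r)\bigr)\sin^2\theta-2H_r\theta'\sin\theta\notag\\
&\geq R+\frac{\sin\theta}{r}\Bigl(\frac{\sin\theta}{r}-7\theta'\Bigr).\label{eq:bend}
\end{align}
Start with $\theta=0$ near $\partial T$. At a fixed radius, bend to a positive angle so small that $\widehat R>\kappa$ persists. Afterwards keep
$$
0\leq\theta'\leq\frac{\sin\theta}{7r},
$$
with equality except on two short smoothing intervals. Then $\widehat R\geq R$ by \eqref{eq:bend}. While equality holds, $r^{1/7}\sin\theta$ is constant. Thus $\theta$ reaches $\pi/2$ after finite length at a radius $\delta_0>0$, which tends to zero with the initial angle. Continue with $\theta=\pi/2$ for length one. Projection to $T$ is the map required in (i).

After scaling by $\delta_0^{-2}$, the metric on $\{r=\delta_0\}$ is $C^2$-close to the round metric, or to the product metric determined by the framing. Join it linearly to that model and then shrink the sphere radius to $\delta$. Along this path the scalar curvature is at least $\delta_0^{-2}>\kappa$, provided $\delta_0$ is small. Now \eqref{eq:concordance} gives (ii) and (iii).
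\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Proposition~\ref{prop:assembly}]
Scale each connected closed orbifold so that $R>1$. For each $0$-surgery, apply Lemma~\ref{lem:neck} at its two points with a common $\delta$, truncate the half-cylinders, and glue. The result $N$ has $R>1$. Each orbifold is compact and contains finitely many surgery points. A divergent path in $N$ must therefore cross infinitely many cylinders of length one, so $N$ is complete.

Choose disjoint, locally finite tubes about the surgery circles in $N$ and apply Lemma~\ref{lem:neck} to each. Close each neck with $D^2\times S^2(\delta)$, where $\delta<1$ and $D^2$ has nonnegative curvature and a product collar. This gives a metric on $M$ with $R>1$.

Let $M'\subset M$ be the union of the unchanged region and the collars in Lemma~\ref{lem:neck}(i). Their projections define a proper, length-nonincreasing map $\pi:M'\to N$. Suppose that $M$ contains a divergent path of finite length. It makes only finitely many crossings of the unit cylinders, and it eventually leaves each of the compact surgery regions. Hence a tail of the path lies in $M'$. Its image under $\pi$ is a divergent path of finite length in $N$, which is impossible.
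\end{proof}

\section{Contractible towers}\label{sec:towers}

\subsection{Two endomorphisms of a free group}

Let $F$ be the free group on $a,b$. Put
$$
c_n:=a^nb^na^{-n}b^{-n},\qquad w_i:=c_i\,c_{i+4}\,c_i\quad(1\leq i\leq4),
$$
and define $\varphi_0,\varphi_1:F\to F$ by
$$
\varphi_0(a)=w_1,\quad\varphi_0(b)=w_2,\qquad
\varphi_1(a)=w_3,\quad\varphi_1(b)=w_4.
$$
Both maps induce zero on the abelianization.

\begin{lemma}\label{lem:words}
The maps $\varphi_0,\varphi_1$ are injective. If $x\neq1$ and $\varphi_\eps(x)$ is conjugate to $\varphi_{\eps'}(x')$, then $\eps=\eps'$ and $x$ is conjugate to $x'$.
\end{lemma}

\begin{proof}
Take a nonempty reduced cyclic word in the letters $w_i^{\pm1}$ and expand it in $a,b$. Cancellation occurs only at junctions $w_iw_k^{-1}$ and $w_i^{-1}w_k$ with $i\neq k$. There two syllables merge into $b^{k-i}$ or $a^{k-i}$, and cancellation stops.

In the resulting reduced cyclic word, the syllables whose exponents exceed $4$ in absolute value form separated blocks $c_{i+4}^{\pm1}$, one for each original letter. A block determines both $i$ and the sign. Thus the expanded word is nontrivial, and its conjugacy class determines the original cyclic word. Both assertions follow.
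\end{proof}

\subsection{Complements of nested handlebodies}

Let $B$ be the oriented $4$-dimensional handlebody with one $0$-handle and two $1$-handles. It is a cap, and $\pi_1(B)=F$. For $\eps\in\{0,1\}$, realize $\varphi_\eps$ by an embedding of the spine of $B$ into $\Int B$, and thicken it to an orientation-preserving embedding $e_\eps:B\to\Int B$.

Fix an embedding $B\subset S^4$. For a sequence $\sigma=(\sigma_1,\sigma_2,\dots)$ in $\{0,1\}$, define
$$
B_1:=B,\qquad B_{j+1}:=e_{\sigma_1}\circ\cdots\circ e_{\sigma_j}(B),\qquad
M_\sigma:=S^4\setminus\bigcap_{j\geq1}B_j.
$$
The sets $U_j^\sigma:=M_\sigma\cap\Int B_j$ form a cofinal sequence of connected neighborhoods of infinity.

\begin{lemma}\label{lem:tower-topology}
The manifold $M_\sigma$ is contractible and is not simply connected at infinity.
\end{lemma}

\begin{proof}
By general position, deleting a graph or its regular neighborhood from the interior of a $4$-manifold does not change the fundamental group. Hence each $S^4\setminus B_j$ is simply connected, and so is their union $M_\sigma$. Alexander duality gives
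$$
\widetilde H_k(M_\sigma;\Z)\cong\varinjlim_j\widetilde H^{3-k}(B_j;\Z).
$$
Only $H^1(B_j)$ is nonzero, and the maps between these groups vanish. So $M_\sigma$ is acyclic and therefore contractible.

In the same way, $\Int B_j\setminus B_k\hookrightarrow B_j$ is an isomorphism on $\pi_1$ for $k>j$. Letting $k\to\infty$ gives $\pi_1(U_j^\sigma)\cong F$. Under these identifications, $U_{j+1}^\sigma\hookrightarrow U_j^\sigma$ induces $\varphi_{\sigma_j}$ up to conjugation. These maps are injective, so every $U_j^\sigma$ contains a loop that is essential in $U_1^\sigma$.
\end{proof}

\begin{lemma}\label{lem:uncountable}
For each $\sigma$, only countably many $M_\tau$ are homeomorphic to $M_\sigma$.
\end{lemma}

\begin{proof}
Given a homeomorphism $\Psi:M_\sigma\to M_\tau$, choose $i$ with $\Psi(U_i^\sigma)\subset U_1^\tau$. Let $f:F\to F$ represent the induced map on fundamental groups. There are countably many pairs $(i,f)$, so it suffices to show that $\sigma$, $i$, and $f$ determine $\tau$.

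For $j>i$ put
$$
G_j:=f\circ\varphi_{\sigma_i}\circ\cdots\circ\varphi_{\sigma_{j-1}}(F).
$$
Up to conjugation, this is the image of $\pi_1(\Psi(U_j^\sigma))$ in $\pi_1(U_1^\tau)$. It is nontrivial because $\Psi(U_j^\sigma)$ contains some $U_l^\tau$. For fixed $k$ and all large $j$ we have $\Psi(U_j^\sigma)\subset U_{k+1}^\tau$. Thus $G_j$ is conjugate into $\varphi_{\tau_1}\circ\cdots\circ\varphi_{\tau_k}(F)$. Applying Lemma~\ref{lem:words} $k$ times to a nontrivial element of $G_j$ recovers $\tau_1,\dots,\tau_k$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{The decomposition and the contractible examples}

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}]
Theorem~\ref{thm:capping} and Proposition~\ref{prop:reduction} give necessity, and Proposition~\ref{prop:assembly} gives sufficiency. If the intersection form of $M$ vanishes, so does that of each $V_j$. Then $b_2(X_j)=0$ by Lemma~\ref{lem:cap-topology}.
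\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contractible}]
By Lemmas~\ref{lem:tower-topology} and~\ref{lem:uncountable}, the manifolds $M_\sigma$ are contractible, are not homeomorphic to $\R^4$, and represent continuum many homeomorphism types.

Exhaust $M_\sigma$ by $K_j:=S^4\setminus\Int B_j$ and take $C_j:=-B_j$. Then $X_1=S^4$, while for $j\geq2$,
$$
X_j=(-B_{j-1})\cup(B_{j-1}\setminus\Int B_j)\cup B_j
$$
is the double of $B$. This double is $(S^1\times S^3)\#(S^1\times S^3)$, which has positive scalar curvature. So $M_\sigma$ satisfies $\mathrm{(PC)}$, and Propositions~\ref{prop:reduction} and~\ref{prop:assembly} give a complete metric with $R\geq1$.

For $j\geq2$, the manifold $X_j$ with its two marked copies of $B$ depends only on $\sigma_{j-1}$. Use one metric for each of these two types, and a common radius $\delta$ in all $0$-surgeries. Each surgery circle lies in two consecutive blocks and the neck between them. Only finitely many configurations occur, and we make identical choices for identical configurations. The metric is then built from finitely many compact pieces glued in finitely many ways. Hence its curvature is bounded and its injectivity radius is positive.
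\end{proof}

\subsection{The signature obstruction}

We use two facts about a closed spin orbifold $X$ and its Dirac operator $D_X$. Kawasaki's index theorem \cite{Kawasaki} gives
\begin{equation}\label{eq:index}
\ind D_X=-\frac18\sign X+\sum_{p\ \mathrm{singular}}\eta_p,
\end{equation}
where $\eta_p$ depends only on the oriented spin model at $p$ and changes sign with the orientation. The orbifold $10/8$ theorem of Fukumoto--Furuta \cite{FF} states that, if $X$ is connected and $b_1(X)=0$, then
$$
\ind D_X=0\qquad\text{or}\qquad 1-b_2^-(X)\leq\ind D_X\leq b_2^+(X)-1.
$$
Spin surgery on loops forming a basis of $H_1(X;\Q)$ makes $b_1$ vanish without changing $b_2^\pm$ or the singular points. Arguing on each component, we conclude that
\begin{equation}\label{eq:FF}
b_2(X)=0\quad\Longrightarrow\quad\ind D_X=0.
\end{equation}
For a spin cap $C$, let $\eta(C)$ be the sum of $\eta_p$ over its singular points.

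\begin{proof}[Proof of Theorem~\ref{thm:signature}]
If $W$ is closed, this is the Lichnerowicz obstruction, so we may assume that $W$ is connected with nonempty boundary. By \cite[\S3]{CMM}, every component of $\partial W$ admits positive scalar curvature. Fix a cap $C$ with $\partial C=\partial W$, and extend the spin structure over it by Lemma~\ref{lem:cap-topology}. We claim that
\begin{equation}\label{eq:signature}
\sign W=-8\,\eta(C).
\end{equation}

Let $W_0\subset\Int W$ be the copy of $W$ obtained by deleting a collar. Apply Theorem~\ref{thm:capping} with $W_0\subset\Int K_1$, and put $V:=K_1\setminus\Int W_0$. This manifold lies in a product $\partial W\times\R$, so its intersection form vanishes. Novikov additivity gives $\sign K_1=\sign W$.

The spin orbifold $X_1=K_1\cup(-C_1)$ has positive scalar curvature. The Lichnerowicz formula, Lemma~\ref{lem:cap-topology}, and \eqref{eq:index} yield
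$$
0=-\frac18\sign W-\eta(C_1).
$$
The spin orbifold $C\cup V\cup(-C_1)$ has $b_2=0$ by Lemma~\ref{lem:cap-topology}. Hence \eqref{eq:index} and \eqref{eq:FF} give $\eta(C)=\eta(C_1)$, which proves \eqref{eq:signature}.

The spin cap $C$ was chosen using only $\partial W$ and its spin structure. If $\partial W=S^3$, we may take $C=D^4$ and obtain $\sign W=0$. The punctured $K3$ surface is the interior of a compact spin manifold with boundary $S^3$ and signature $-16$, so it is excluded.
\end{proof}

Capping also excludes the classical large exotic $\R^4$ built from the $K3$ surface. This manifold $E$ has a neighborhood of infinity diffeomorphic to one in a smooth open manifold $Z$, where $Z$ is homeomorphic to a punctured closed manifold with intersection form $E_8\oplus E_8$, up to sign; see \cite[\S9.4]{GS}.

\begin{corollary}\label{cor:exotic}
No smoothing of $\R^4$ that contains $E$ as an open subset admits a complete metric with $R\geq1$.
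\end{corollary}

\begin{proof}
Choose a collared topological ball $D\subset E$ whose exterior and boundary lie in the common neighborhood of infinity. If the metric exists, apply Theorem~\ref{thm:capping} with $D\subset\Int K_1$. Then $b_2(X_1)=0$. Remove small cones about the vertices of $C_1$ and double along the resulting rational homology spheres. We obtain a closed oriented smooth manifold with $b_2=0$ that contains a neighborhood of $D$. Replacing $D$ by the corresponding compact part of $Z$ gives a closed smooth manifold with intersection form $\pm(E_8\oplus E_8)$. This contradicts Donaldson's theorem that a definite form of a closed oriented smooth $4$-manifold is diagonalizable \cite{Donaldson}.
\end{proof}

\subsection{Aspherical manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
Let $M$ be as in the statement and put $G:=\pi_1(M)$. This group is torsion-free. In the exhaustion of Theorem~\ref{thm:capping}, the fundamental group of each component of $Y_j$ is a free product of finite groups and a free group. Its map to $G$ kills the finite factors. Since $M$ is aspherical, $Y_j\hookrightarrow M$ factors up to homotopy through a graph. Therefore, for every $G$-module $A$,
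\begin{equation}\label{eq:restriction}
H^k(M;A)\longrightarrow H^k(Y_j;A)\quad\text{is zero for }k\geq2.
\end{equation}

Let $I$ be a coinduced $G$-module, so that $H^i(M;I)=0$ for $i>0$. We show that $H_k(M;I)=0$ for $k=2,3$. Put $I^\vee:=\Hom(I,\Q/\Z)$. Then
$$
H^k(M;I^\vee)=\Hom\bigl(H_k(M;I),\Q/\Z\bigr),
$$
so it is enough to prove $\langle c,z\rangle=0$ for all $c\in H^k(M;I^\vee)$ and $z\in H_k(M;I)$.

Represent $z$ in some $K_j$, and let $\zeta\in H^{4-k}(K_j,Y_j;I)$ be its Poincar\'e dual. The image of $\zeta$ in $H^{4-k}(K_j;I)$ is the restriction of its extension by zero to $M$, and so it vanishes. By \eqref{eq:restriction}, the class $c|_{K_j}$ lifts to $c'\in H^k(K_j,Y_j;I^\vee)$. Because $c'$ is a relative class, $c'\smile\zeta$ depends only on the absolute image of $\zeta$. Thus
$$
\langle c,z\rangle=\pm\langle c'\smile\zeta,[K_j,Y_j]\rangle=0.
$$

Every module $A$ embeds in a coinduced module $I$. For $k=2,3$, the long exact sequence now gives a surjection $H_{k+1}(M;I/A)\to H_k(M;A)$. Since $M$ is open, $H_4$ vanishes for all coefficients. Hence so does $H_3$, and then $H_2$. Thus $G$ has homological dimension at most one, which means that its augmentation ideal is flat. If $G$ is finitely presented, this ideal is a finitely presented flat module and hence projective. Then $G$ is free by Stallings's theorem \cite{Stallings}.

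Conversely, write a countable locally free group as an increasing union of finitely generated free groups $F_j$. Choose oriented $4$-dimensional $1$-handlebodies $K_j$ with $\pi_1(K_j)=F_j$, and embeddings $K_j\subset\Int K_{j+1}$ that induce the inclusions. Their union $M$ is aspherical and has the given fundamental group. With $C_j:=K_j$, the manifold $X_j$ is the double of $K_j$. It is $S^4$ or a connected sum of copies of $S^1\times S^3$, so $M$ satisfies $\mathrm{(PC)}$. Propositions~\ref{prop:reduction} and~\ref{prop:assembly} provide the metric.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K.~Akutagawa and B.~Botvinnik, \emph{The relative Yamabe invariant}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem{AnYoon} J.~An and S.~Yoon, \emph{Contractible 4-manifolds with nonnegative Ricci curvature and Euclidean volume grow}\emph{th}, arXiv:2611.32112.

\bibitem{BLM} R.~Bamler, C.~Li, and C.~Mantoulidis, \emph{Decomposing 4-manifolds with positive scalar curvature}, Adv. Math. \textbf{430} (2023).

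\bibitem{BBM} L.~Bessi\`eres, G.~Besson, and S.~Maillot, \emph{Ricci flow on open 3-manifolds and positive scalar curvature}, Geom. Topol. \textbf{15} (2011).

\bibitem{CC} J.~H.~Case and R.~E.~Chamberlin, \emph{Characterizations of tree-like continua}, Pacific J. Math. \textbf{10} (1960).

\bibitem{CWY} S.~Chang, S.~Weinberger, and G.~Yu, \emph{Taming 3-manifolds using scalar curvature}, Geom. Dedicata \textbf{148} (2010).

\bibitem{CLX} O.~Chodosh, Y.~Lai, and K.~Xu, \emph{3-manifolds with positive scalar curvature and bounded geometry}, preprint (2025).

\bibitem{ChodoshLi} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. \textbf{199} (2024).

\bibitem{CMM} O.~Chodosh, D.~Maximo, and A.~Mukherjee, \emph{Complete Riemannian 4-manifolds with uniformly positive scalar curvature}, arXiv:2407.05574.

\bibitem{Deng} J.~Deng, \emph{Locally conformally flat manifolds with positive scalar curvature: Kleinian groups, moduli spaces, and Euclidean rigidity}, arXiv:2609.02267.

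\bibitem{Donaldson} S.~K.~Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem{FF} Y.~Fukumoto and M.~Furuta, \emph{Homology 3-spheres bounding acyclic 4-manifolds}, Math. Res. Lett. \textbf{7} (2000).

\bibitem{Gajer} P.~Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. \textbf{5} (1987).

\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{4-Manifolds and Kirby Calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol.~1, World Scientific, 2023.

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem{Kawasaki} T.~Kawasaki, \emph{The index of elliptic operators over $V$-manifolds}, Nagoya Math. J. \textbf{84} (1981).

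\bibitem{Marques} F.~C.~Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. \textbf{176} (2012).

\bibitem{Miao} P.~Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002).

\bibitem{Perelman} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{Stallings} J.~Stallings, \emph{On torsion-free groups with infinitely many ends}, Ann. of Math. \textbf{88} (1968).

\bibitem{Wang} J.~Wang, \emph{Topology of 3-manifolds with uniformly positive scalar curvature}, arXiv:2212.14383.

\bibitem{WangZhu} Z.~Wang and J.~Zhu, \emph{Uniform positive scalar curvature from supercritical quadratic decay}, arXiv:2610.05933.

\bibitem{YouZhang} J.~You and H.~Zhang, \emph{Topological rigidity of contractible 3-manifolds and handlebody interiors under nonnegative scalar curvature}, arXiv:2607.25015.

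\end{thebibliography}

\end{document}
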